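\documentclass[11pt,reqno]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\sn}{\mathsf s}
\newcommand{\cs}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}

\title{Obata's theorem for $Q$-curvatures of every order}
\author{Claude}
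\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M^n,g)$, $n\ge3$, be a closed connected Einstein manifold with positive
scalar curvature, and let $2\le 2k\le n+2$. We prove that every metric
conformal to $g$ with constant $Q$-curvature of order $2k$ is Einstein. This
was known for $k=1$, for $k=2$, and for $k=3$ with $n\ge6$. The underlying
Liouville theorem needs only a lower Ricci bound, and it also covers fractional
orders and subcritical nonlinearities. The main tool is a sharp isoperimetric
inequality for the harmonic measures of the hyperbolic cone over $M$. It allows
the method of moving spheres to be used on a manifold with no symmetries.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a smooth closed connected manifold with $n\ge3$ and
$\Ric\ge(n-1)g$. Write the eigenvalues of $-\Delta$ as $\ell(\ell+n-1)$ with
real $\ell\ge0$, and let $f=\sum_\ell f_\ell$ be the corresponding expansion of
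a function. For $\gamma>0$ put
\begin{equation}\label{eq:P}
 \beta=\frac n2-\gamma,\qquad q=\frac n2+\gamma,\qquad
 P_{2\gamma}f=\sum_\ell\frac{\Gamma(\ell+q)}{\Gamma(\ell+\beta)}f_\ell ,
\end{equation}
and, for $w\in C^\infty(M)$,
\[
 \mathcal N_\gamma(w)=
 \begin{cases}
  \beta^{-1}P_{2\gamma}(e^{\beta w}),&\beta\ne0,\\
  P_nw+\Gamma(n),&\beta=0.
 \end{cases}
\]
For an integer $\gamma=k$,
\[
 P_{2k}=\prod_{j=1}^k\Bigl(-\Delta+\bigl(\tfrac n2-j\bigr)\bigl(\tfrac n2+j-1\bigr)\Bigr).
\]
If $\Ric=(n-1)g$, this is the GJMS operator of $g$ \cite{GJMS,Gover}, and the
$Q$-curvature of order $2k$ of a conformal metric is
\begin{equation}\label{eq:Q}
 Q_{2k}(e^{2w}g)=e^{-qw}\mathcal N_k(w).
\end{equation}
When $n$ is even and $2k>n$, there is no GJMS operator on general manifolds. In
that case we follow \cite{Gover} and take \eqref{eq:Q} as the definition in an
Einstein conformal class.

\subsection*{Previous results}
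In the conformal class of a positive Einstein metric, constant $Q_{2k}$ is
known to force the Einstein condition in the following cases:
\begin{itemize}
\item $k=1$, by Obata \cite{Obata};
\item $k=2$, by V\'etois \cite{Vetois} (see also Case \cite{Case});
\item $k=3$ and $n\ge6$, by Lin and Wu \cite{LinWu};
\item the round sphere, by the methods of moving planes and moving spheres
\cite{ChangYang,WeiXu,CLO,Li}.
\end{itemize}
The first three results use integral identities whose complexity grows quickly
with $k$. The extension to all orders is an open problem; see
\cite[Section~4.2]{CaseGover} and \cite{LinWu}. To our knowledge, no case with
$k\ge4$ was known on general Einstein manifolds.

\subsection*{New results}

\begin{mainthm}\label{thm:A}
Let $(M^n,g)$, $n\ge3$, be a closed connected Einstein manifold with positive
scalar curvature, and let $k$ be an integer with $2\le2k\le n+2$. If a smooth
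metric $\hat g$ conformal to $g$ has constant $Q_{2k}$, then $\hat g$ is
Einstein. More precisely, $\hat g$ is a constant multiple of $g$, unless $(M,g)$
is a round sphere. In that case $\hat g$ is a constant multiple of $\phi^*g$
for a conformal diffeomorphism $\phi$.
\end{mainthm}

This covers every subcritical order, and Branson's critical $Q$-curvature in
every even dimension. For even $n$ the range of $k$ is optimal
(Remark~\ref{rem:sharp}). Theorem~\ref{thm:A} follows from a Liouville theorem
in which $g$ need not be Einstein and the order need not be an integer.

\begin{mainthm}\label{thm:B}
Let $(M^n,g)$, $n\ge3$, be closed and connected, with $\Ric\ge(n-1)g$, and not
isometric to the unit sphere. Let $0<\gamma<\frac n2+1$ and $w\in C^\infty(M)$.
Suppose that $f=\mathcal N_\gamma(w)$ is positive and that
\begin{equation}\label{eq:hyp}
 |\log f(x)-\log f(x')|\le q\,|w(x)-w(x')|\qquad\text{for all }x,x'\in M.
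\end{equation}
Then $w$ is constant.
\end{mainthm}

For example, if $0<\gamma<\frac n2$ and $|p|\le\frac{n+2\gamma}{n-2\gamma}$,
then every smooth positive solution of $P_{2\gamma}u=u^p$ on such a manifold is
constant. For $\gamma=1$ and $p>1$ this is contained in the work of
Bidaut-V\'eron and V\'eron \cite{BV}. We also extend Beckner's inequality
\cite{Beckner} from the sphere.

\begin{maincor}\label{cor:C}
Let $(M^n,g)$ be closed and connected with $\Ric\ge(n-1)g$, and let $\mu$ be its
normalized volume measure. For every integer $1\le k<\frac n2$ and every
$u\in C^\infty(M)$,
\[
 \int_M uP_{2k}u\,d\mu\ge\frac{\Gamma(\frac n2+k)}{\Gamma(\frac n2-k)}
 \Bigl(\int_M|u|^{\frac{2n}{n-2k}}d\mu\Bigr)^{\frac{n-2k}n}.
\]
In particular, a positive Einstein metric minimizes the volume-normalized total
$Q_{2k}$-curvature in its conformal class.
\end{maincor}

\subsection*{Method}
On the sphere, the moving-sphere inequalities for all reflections in
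hyperplanes at distance at least $R$ from the origin of hyperbolic space can be
expressed as a single modulus of continuity:
\begin{equation}\label{eq:modulus}
 |w(x)-w(x')|\le\omega_R(d(x,x')),\qquad
 \omega_R(d)=2\arsinh\bigl(\sinh R\,\sin\tfrac d2\bigr).
\end{equation}
This condition makes sense on $M$. We show that a solution satisfying it with
$R>0$ also satisfies it with a smaller $R$. To do so, we write
$P_{2\gamma}^{-1}f$ as an integral of the quantiles of $f$ with respect to the
harmonic measures of the hyperbolic cone over $M$. The reflection then acts on
the parameters of the quantiles instead of on $M$. The quantiles are compared
by means of a sharp isoperimetric inequality, Theorem~\ref{thm:iso}.

The final reflection step is modeled on the integral form of the moving plane
and moving sphere methods \cite{CLO,Li}. The use of moduli of continuity under
Ricci bounds is inspired by Andrews and Clutterbuck \cite{AC}.
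Lemma~\ref{lem:grad} is a gradient comparison in the style of Kr\"oger
\cite{Kroger}. Theorem~\ref{thm:iso} is a finite-dimensional analogue of the
Bakry--Ledoux inequality for heat kernel measures \cite{BL}. The operator $\cA$
in its proof is modeled on the generator of the evolution of domains studied by
Coulibaly-Pasquier and Miclo \cite{CM}.

\section{Harmonic measures of the hyperbolic cone}\label{sec:cone}

In Sections~\ref{sec:cone}--\ref{sec:proofB}, $(M,g)$ is as in
Theorem~\ref{thm:B}. By the Lichnerowicz--Obata theorem, the least nonzero value
of $\ell$ is $\ell_1>1$. By the theorems of Myers and Cheng \cite{Cheng},
$\diam M<\pi$. Volumes and hypersurface areas are both divided by the volume of
$M$, and $\mu$ is the normalized volume. We use the functions
\[
 \theta(s)=2\arctan e^s,\qquad
 V(\vartheta)=\kappa_n\int_0^\vartheta\sin^{n-1}u\,du,\qquad
 \Phi=V\circ\theta,
\]
where $\kappa_n$ is chosen so that $V(\pi)=1$. Thus
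\[
 \theta'(s)=\sin\theta(s)=\sech s,\qquad \cos\theta(s)=-\tanh s,\qquad
 \Phi'(s)=\kappa_n\sech^ns .
\]
The L\'evy--Gromov inequality \cite[Appendix~C]{Gromov} says that a subset of
$M$ of measure $V(\vartheta)$ has perimeter at least $V'(\vartheta)$.

The \emph{hyperbolic cone} is $(0,\infty)\times M$ with the metric
$g_+=dr^2+\sinh^2r\,g$. It satisfies $\Ric_{g_+}\ge-ng_+$. Put $\tau=\coth r$.
A function $\psi(\tau)f_\ell(x)$ is $g_+$-harmonic if
\begin{equation}\label{eq:ode}
 (\tau^2-1)\psi''-(n-2)\tau\psi'-\ell(\ell+n-1)\psi=0 .
\end{equation}
A solution with $\psi_\ell(1)=1$ is
\begin{equation}\label{eq:psi}
 \psi_\ell(\tau)=\frac1{Z_\ell}\int_{-1}^1
   \frac{(1-u^2)^{\ell+\frac n2-1}}{(\tau-u)^{\ell}}\,du,\qquad
 Z_\ell=2^{\ell+n-1}\mathrm B\bigl(\tfrac n2,\ell+\tfrac n2\bigr).
\end{equation}
Indeed, the operator in \eqref{eq:ode} maps the integrand to
$-\ell\,\partial_u[(1-u^2)^{\ell+n/2}(\tau-u)^{-\ell-1}]$.

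Formula \eqref{eq:psi} expresses $\psi_\ell$ as the mean of
$(\frac{1-u}{\tau-u})^\ell$ under a Beta distribution. The mean of $(1-u)^{-1}$
under this distribution is $\frac{\ell+n-1}{n-2}$. Hence
\begin{equation}\label{eq:psibounds}
 0<\psi_\ell\le\Bigl(\frac2{\tau+1}\Bigr)^{\ell},\qquad
 (\tau-1)^j|\psi_\ell^{(j)}|\le(\ell+j)^j\psi_\ell,\qquad
 |\psi_\ell'|\le\frac{\ell(\ell+n-1)}{n-2}.
\end{equation}
Define the harmonic extension of $f$ by
\[
 h_f(r,x)=\sum_\ell\psi_\ell(\coth r)f_\ell(x)=\int_MK(r,x,z)f(z)\,d\mu(z),
\]
and write $h_E$ when $f$ is the indicator function of a set $E$. The bounds
\eqref{eq:psibounds}, together with the usual polynomial bounds for eigenvalues
and eigenfunctions, give the following facts.
\begin{itemize}
\item[(H1)] $K$ is smooth and symmetric in $x,z$, and $\int K\,d\mu(z)=1$.
\item[(H2)] As $r\to0$, $K-1=O(r^{\ell_1})$ and
$|\nabla K|_{g_+}=O(r^{\ell_1-1})$, uniformly in $x,z$.
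\item[(H3)] If $f$ is smooth, then $h_f$ is a $C^1$ function of $(\tau,x)$ up to
$\tau=1$, where it equals $f$. So $h_f-f=O(\sinh^{-2}r)$ and
$|\nabla h_f|_{g_+}\to0$ uniformly as $r\to\infty$.
\end{itemize}
By (H2), (H3) and the maximum principle, $h_f\ge0$ for smooth $f\ge0$. Thus
$K\ge0$. Since $K$ is harmonic in $(r,z)$, the strong maximum principle gives
$K>0$.

\begin{lemma}\label{lem:mellin}
If $0<\gamma<\frac n2$ and $f$ is smooth, then
\[
 \int_1^\infty(\tau-1)^{q-1}(\tau^2-1)^{-n/2}h_f(r,x)\,d\tau
 =\frac{2^{-\beta}\Gamma(q)\Gamma(\gamma)}{\Gamma(n/2)}\,P_{2\gamma}^{-1}f(x).
\]
\end{lemma}

\begin{proof}
The substitution $(\tau-u)(\tau-u')=\tau^2-1$ in \eqref{eq:psi} gives
\[
 (\tau^2-1)^{-n/2}\psi_\ell(\tau)
 =\frac1{Z_\ell}\int_{-1}^1\frac{(1-u^2)^{\ell+\frac n2-1}}{(\tau-u)^{\ell+n}}\,du.
\]
Also $\int_1^\infty(\tau-1)^{q-1}(\tau-u)^{-\ell-n}d\tau
=\mathrm B(q,\ell+\beta)(1-u)^{-\ell-\beta}$. So the integral in the lemma
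multiplies $f_\ell$ by
\[
 2^{-\beta}\,\frac{\mathrm B(q,\ell+\beta)\,\mathrm B(\gamma,\ell+\frac n2)}
 {\mathrm B(\frac n2,\ell+\frac n2)}
 =\frac{2^{-\beta}\Gamma(q)\Gamma(\gamma)}{\Gamma(n/2)}\,
  \frac{\Gamma(\ell+\beta)}{\Gamma(\ell+q)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:grad}
If $0<\mu(E)<1$, then $|\nabla\Phi^{-1}(h_E)|_{g_+}\le1$. In particular
$\vartheta=V^{-1}(h_E)$ satisfies $|\partial_r\vartheta|\le\sin\vartheta$.
\end{lemma}

\begin{proof}
Since $K$ is smooth, approximation in $L^1$ reduces the claim to
$b=\Phi^{-1}(h_f)$ with $f$ smooth and $0<f<1$. Put $W=|\nabla b|^2_{g_+}$. Then
$\Delta_{g_+}b=nW\tanh b$, and $W\to0$ at both ends of the cone by (H2) and
(H3). At a positive maximum of $W$, the vector $\nabla b$ lies in the kernel of
$\nabla^2b$. Hence $|\nabla^2b|^2\ge(\Delta_{g_+}b)^2/n$ there. Bochner's
formula at that point gives
\[
 0\ge\tfrac12\Delta_{g_+}W\ge nW^2\tanh^2b+nW^2\sech^2b-nW=nW(W-1).\qedhere
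\]
\end{proof}

\section{A sharp isoperimetric inequality}\label{sec:iso}

Fix $x\in M$ and regard $K=K(r,x,z)$ as a function of $(r,z)$. For a set $E$ of
finite perimeter with $0<\mu(E)<1$, define $F$, $\vartheta\in(0,\pi)$ and $\Pi$
by
\[
 F(r,E)=\int_EK=V(\vartheta(r,E)),\qquad \Pi(r,E)=\int_{\partial^*E}K .
\]

\begin{theorem}\label{thm:iso}
For all $r>0$ and all such $E$,
\begin{equation}\label{eq:iso}
 \Pi\ge V'(\vartheta)\bigl(\cosh r+\sinh r\,\cot\vartheta\;\partial_r\vartheta\bigr).
\end{equation}
\end{theorem}

As $r\to0$, this becomes the L\'evy--Gromov inequality. On the unit sphere, the
two sides agree for every geodesic ball and every $(r,x)$. We first prove a
crude bound.

\begin{lemma}\label{lem:cheeger}
For every $\delta>0$ there is $c_\delta>0$ such that
$\Pi(r,E)\ge c_\delta\cosh r$ whenever $\delta\le F(r,E)\le1-\delta$.
\end{lemma}

\begin{proof}
Choose a smooth function $f\ge d(x,\cdot)^2$ with $f(x)=0$. Then (H3) gives
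$\int d(x,\cdot)^2K\,d\mu=O(\sinh^{-2}r)$. So there is $L$ such that, for all
large $r$, the complement of the ball $B=B(x,L/\sinh r)$ has $K\mu$-measure at
most $\delta/2$. Both $E\cap B$ and $B\setminus E$ then have $K\mu$-measure at
least $\delta/2$.

The Cheng--Yau estimate for positive harmonic functions \cite{ChengYau} bounds
$|\nabla\log K|_{g_+}$ uniformly for $r\ge2$. Hence $\max_BK/\min_BK$ is bounded
independently of $r$. The relative isoperimetric inequality in the small ball
$B$ bounds the perimeter of $E$ in $B$ from below by a constant times
$L^{-1}\sinh r\,\min\{\mu(E\cap B),\mu(B\setminus E)\}$. This proves the claim
for $r\ge r_0$, with $r_0$ large.

For $r\le r_0$, $K$ lies between two positive constants, and the claim follows
from the isoperimetric inequality on $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
We abbreviate
\[
 m=n-1,\quad C=\cosh r,\quad S=\sinh r,\quad
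 \sn=\sin\vartheta,\quad\cs=\cos\vartheta,\quad
 I=V'(\vartheta)=\kappa_n\sn^m .
\]
Use the variable $t=\log\tanh(r/2)$. Then $\partial_t=S\partial_r$ and
$\partial_tC=S^2$, and the harmonicity of $K$ reads
\begin{equation}\label{eq:Kt}
 K_{tt}+mCK_t+\Delta K=0 .
\end{equation}
We must show that
\[
 Y(r,E):=\sn\Pi-\cs F_t-CI\sn\ge0 .
\]
We apply the maximum principle in the pair $(r,E)$.

\smallskip
\emph{Step 1: a minimizer.}
Suppose that $Y$ takes a negative value. Then there is $\delta_0>0$ such that
$J_\eps=Y/C^{1+\eps}$ has infimum less than $-\delta_0$ for all $\eps\in(0,1]$.
Lemma~\ref{lem:grad} gives $|F_t|\le SI\sn$, so
\[
 Y\ge\sn(\Pi-e^rI)\ge-2\kappa_nC\sn^n .
\]
Consider the pairs $(r,E)$ with $J_\eps\le-\delta_0$. They satisfy $\Pi\le e^rI$
and $2\kappa_n\sn^n\ge\delta_0C^\eps$. Thus $r$ and $\Pi$ are bounded above, and
\begin{equation}\label{eq:Fdelta}
 \delta\le F\le1-\delta\qquad\text{with $\delta>0$ independent of $\eps$.}
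\end{equation}
By (H2) and the L\'evy--Gromov inequality, $\Pi-e^rI\ge-o(1)$ as $r\to0$,
uniformly in $E$. So $r$ is also bounded away from $0$. By compactness in $BV$
and lower semicontinuity of the weighted perimeter, $J_\eps$ attains its
infimum at some pair $(r,E)$. The rest of the proof takes place at this pair.

\smallskip
\emph{Step 2: regularity.}
For this $r$, the inequality $Y(r,E')\ge Y(r,E)$ bounds $\Pi(r,E')$ from below
by a smooth function of $\int_{E'}K$ and $\int_{E'}K_t$, with equality at
$E'=E$. So there is $\Lambda$ such that
\[
 \Pi(r,E)\le\Pi(r,E')+\Lambda\,\mu(E\triangle E')
\]
whenever $E\triangle E'$ lies in a small ball. Thus $E$ is an almost minimizer
of perimeter for the smooth metric $K^{2/m}g$.

By the standard regularity theory (see \cite[Part~III]{Maggi}, and
\cite{Morgan} for the Riemannian setting), after changing $E$ by a null set,
$\partial E$ is the disjoint union of a $C^{1,\alpha}$ hypersurface $\Sigma$
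and a compact singular set of Hausdorff dimension at most $n-8$. The singular
set is empty if $n\le7$. The area of $\Sigma$ in any ball of radius $\rho$ is
$O(\rho^{n-1})$.

Let $\nu$ be the outer unit normal, $\II$ the second fundamental form and
$H=\tr\II$. The Euler--Lagrange equation is
$KH+K_\nu=\lambda_1K+\lambda_2K_t$ with constants $\lambda_1,\lambda_2$. So
$\Sigma$ is smooth and $H$ is bounded. Cover the singular set by finitely many
balls with $\sum\rho_i^{n-3}$ small and cut off on these balls, as in
\cite{MR}. This gives $\phi_j\in C_c^\infty(\Sigma)$ with
\[
 0\le\phi_j\le1,\qquad\phi_j\to1\ \text{pointwise},\qquad
 \int_\Sigma|\nabla\phi_j|^2\to0 .
\]

\smallskip
\emph{Step 3: a second-order operator.}
For $\phi\in C_c^\infty(\Sigma)$, let $E^\phi_u$ be obtained by moving $\Sigma$
a distance $u\phi$ along normal geodesics. For a smooth function $\cF$ of
$(t,F,F_t,\Pi)$, define
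\begin{align*}
 \cF'&=\lim_{j\to\infty}\frac d{du}\Big|_{u=0}\cF(E_u^{\phi_j}),\\
 \cA\cF&=\lim_{j\to\infty}\Bigl[\frac{d^2}{du^2}\Big|_{u=0}\cF(E_u^{\phi_j})
  -\frac d{du}\Big|_{u=0}\cF\bigl(E_u^{H\phi_j^2}\bigr)\Bigr].
\end{align*}
We check that these limits exist. For a functional $\int_E\rho$ with $\rho$
smooth, the bracket equals $\int_\Sigma\rho_\nu\phi_j^2$. This tends to
$\int_E\Delta\rho$. For $\Pi$, the first and second variation formulas show
that the bracket equals
\[
 \int_\Sigma K|\nabla\phi_j|^2
 +\int_\Sigma\bigl(\Delta K-\Delta_\Sigma K-(|\II|^2+\Ric(\nu,\nu))K\bigr)\phi_j^2 .
\]
Here $\int_\Sigma\phi_j^2\Delta_\Sigma K\to0$, by integration by parts. The
bracket for $Y$ is nonnegative by minimality. Since
$\partial Y/\partial\Pi=\sn>0$ and all the other terms are bounded, Fatou's
lemma gives $\int_\Sigma|\II|^2<\infty$. So all the limits exist.

Put
\[
 \cL=\partial_t^2+mC\partial_t+\cA,\qquad D\cF=(\cF',\partial_t\cF)\in\R^2 .
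\]
The ordinary chain rule gives
\[
 \cL\bigl(\Psi(\cF_1,\dots,\cF_N)\bigr)
 =\sum_i\Psi_i\,\cL\cF_i+\sum_{i,j}\Psi_{ij}\,D\cF_i\cdot D\cF_j .
\]
By minimality, $DJ_\eps=0$ and $\cL J_\eps\ge0$. We have $\cL C=(n+1)CS^2$.
Therefore, with $\chi=(1+\eps)S^2/C$,
\begin{equation}\label{eq:min}
 DY=\chi Y\,(0,1),\qquad
 \cL Y\ge(1+\eps)\Bigl((n+1)S^2+\eps\frac{S^4}{C^2}\Bigr)Y .
\end{equation}

Let $\bar H=\Pi^{-1}\int_\Sigma HK$. From \eqref{eq:Kt}, its $t$-derivative,
the Ricci bound and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:basic}
\begin{gathered}
 \cL F=0,\qquad \cL F_t=-mS^2F_t,\\
 \cL\Pi=-\int_\Sigma\bigl(|\II|^2+\Ric(\nu,\nu)\bigr)K
       \le-\Bigl(\frac{\bar H^2}m+m\Bigr)\Pi .
\end{gathered}
\end{equation}
Moreover $F'=\Pi$ and $(F_t)'=\Pi_t$, and
\begin{equation}\label{eq:trace}
 \Pi'=\int_\Sigma(K_\nu+HK)=-F_{tt}-mCF_t+\bar H\Pi .
\end{equation}

\smallskip
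\emph{Step 4: computation of $\cL Y$.}
Write $D\vartheta=(p,\alpha)=I^{-1}(\Pi,F_t)$ and $G=p^2+\alpha^2$. In the
orthonormal basis $e_1=(\sn,-\cs)$, $e_2=(\cs,\sn)$ we have
$D\vartheta=Ue_1+We_2$, where
\[
 U=\sn p-\cs\alpha,\qquad W=\cs p+\sn\alpha .
\]
Put $y=Y/I=U-C\sn$, which is negative. The matrix
\[
 T=\frac1I\begin{pmatrix}\Pi'&\Pi_t\\(F_t)'&F_{tt}\end{pmatrix}
\]
is symmetric, and $\tr T=\bar Hp-mC\alpha$ by \eqref{eq:trace}. The first
equation in \eqref{eq:min} reads
\[
 Te_1+(W-nC\cs)D\vartheta=(S^2\sn+\chi y)(0,1).
\]
Take the inner product with $Ue_2-We_1=(-\alpha,p)$, which is orthogonal to
$D\vartheta$. This gives $U\,T(e_1,e_2)-W\,T(e_1,e_1)=(S^2\sn+\chi y)p$. Adding
$W\tr T$ to both sides, we obtain
\begin{equation}\label{eq:cross}
 T(e_2,D\vartheta)=(S^2\sn+\chi y)p+W(\bar Hp-mC\alpha).
\end{equation}

From $\cL F=0$ we get $\cL\vartheta=-m(\cs/\sn)G$, and hence
\[
 \cL\sn=-\Bigl(\frac{m\cs^2}\sn+\sn\Bigr)G,\qquad
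 \cL\cs=(m-1)\cs G,\qquad \cL(I\sn)=-nI\sn G .
\]
Together with \eqref{eq:basic}, these give
\begin{align*}
 I^{-1}\cL(\sn\Pi-\cs F_t)&\le-\sn p\Bigl(\frac{\bar H^2}m+m\Bigr)+mS^2\cs\alpha
   -G\Bigl(\frac{m\cs W}\sn+U\Bigr)+2T(e_2,D\vartheta),\\
 I^{-1}\cL(CI\sn)&=-nC\sn G+2nS^2\cs\alpha+(n+1)CS^2\sn .
\end{align*}
Subtract the second line from the first and insert \eqref{eq:cross}. Then use
$-\sn p\bar H^2/m+2Wp\bar H\le mW^2p/\sn$. The result is
\[
 I^{-1}\cL Y\le\bigl((n+1)S^2+2\chi p-G\bigr)y
 +m\Bigl[\frac W\sn(Wp-\cs G)-2CW\alpha+C\sn G-C^2\sn p\Bigr].
\]
We have $Wp-\cs G=U\alpha$ and $\sn G=Up+W\alpha$. So the square bracket equals
\[
 (U-C\sn)\Bigl(\frac{W\alpha}\sn+Cp\Bigr)=y\Bigl(G-\frac{py}\sn\Bigr).
\]
Since $Y$ and $y$ are negative and $p>0$, we conclude that
\begin{equation}\label{eq:LY}
\begin{aligned}
 \cL Y&\le\Bigl((n+1)S^2+2\chi p+(n-2)G-\frac{mpy}\sn\Bigr)Y\\
 &\le\bigl((n+1)S^2+2\chi p\bigr)Y .
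\end{aligned}
\end{equation}

\smallskip
\emph{Step 5: conclusion.}
Compare \eqref{eq:LY} with \eqref{eq:min} and divide by $Y<0$. This gives
\[
 2\chi p\le\eps(n+1)S^2+\eps(1+\eps)S^2 .
\]
Hence $\Pi=Ip\le\frac12\kappa_n(n+2)\,\eps\cosh r$. For small $\eps$, this
contradicts Lemma~\ref{lem:cheeger} and \eqref{eq:Fdelta}.
\end{proof}

\section{Comparison of sets and quantiles}\label{sec:quantile}

For $c>1$ let $\Omega_c=\{(s,\sigma)\in\R^2:\cosh(s-\sigma)<c\}$. Given
$(s,\sigma)\in\Omega_c$, put $\varphi=\theta(s)$ and $\varrho=\theta(\sigma)$,
and define real numbers $\tau,\eta$ by
\begin{equation}\label{eq:zeta}
 \tau+i\eta=e^{i\varrho}(\cos\varphi-ic\sin\varphi).
\end{equation}
Then
\begin{equation}\label{eq:zeta2}
\begin{aligned}
 \tau-1&=\sin\varphi\sin\varrho\,\bigl(c-\cosh(s-\sigma)\bigr)>0,\\
 \tau^2+\eta^2-1&=(c^2-1)\sin^2\varphi .
\end{aligned}
\end{equation}
Define $r>0$ and $b\in\R$ by
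\begin{equation}\label{eq:rb}
 \coth r=\tau,\qquad\sinh b=\eta\sinh r .
\end{equation}
Note that $\cosh^2b=(\tau^2+\eta^2-1)\sinh^2r$.

For $x\in M$ and a closed set $E\subset M$, say that $(x,E)$ \emph{dominates}
$(s,\sigma)$ if $h_E(r,x)\ge\Phi(b)$. The motivation is that, on the unit
sphere, equality holds when $E$ is a ball of radius $\varrho$ whose center is at
distance $\varphi$ from $x$. Write $E_\eps=\{z:d(z,E)\le\eps\}$.

\begin{proposition}\label{prop:compare}
Let $(s',\sigma'),(s,\sigma)\in\Omega_c$ with $s'\le s$ and $\sigma'\le\sigma$,
and let $d(x,x')\le\theta(s)-\theta(s')$. If $(x',E)$ dominates $(s',\sigma')$,
then $(x,E_{\theta(\sigma)-\theta(\sigma')})$ dominates $(s,\sigma)$.
\end{proposition}

\begin{proof}
Domination implies $\mu(E)>0$, and we may assume $\mu(E)<1$.

\emph{Case 1: $\sigma=\sigma'$.}
We vary $\varphi$ with $\varrho$ fixed. From \eqref{eq:zeta}--\eqref{eq:rb},
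\[
 \tanh b=\frac{\cot\varphi\sin\varrho-c\cos\varrho}{\sqrt{c^2-1}},\qquad
 \tau_\varphi^2+\tau^2-1=(c^2-1)\sin^2\varrho,\qquad
 r_\varphi=-\tau_\varphi\sinh^2r .
\]
It follows that
\[
 -b_\varphi=\sqrt{c^2-1}\,\sin\varrho\,\sinh^2r=\sqrt{r_\varphi^2+\sinh^2r}.
\]
Let $x(\varphi)$, $\theta(s')\le\varphi\le\theta(s)$, be a path from $x'$ to $x$
with speed at most $1$. The curve $(r(\varphi),x(\varphi))$ has $g_+$-speed at
most $-b_\varphi$. By Lemma~\ref{lem:grad}, $\Phi^{-1}(h_E)-b$ is nondecreasing
along it. This proves the claim.

\emph{Case 2: $s=s'$, so that $x=x'$.}
We vary $\varrho$ with $\varphi$ fixed, starting from
$\varrho'=\theta(\sigma')$. Put $\Theta=\theta(b)$, so that $\Phi(b)=V(\Theta)$
and $\cot\Theta=-\sinh b$. Since $\tau_\varrho=-\eta$ and $\eta_\varrho=\tau$,
\[
 r_\varrho=-\sinh r\,\cot\Theta,\qquad\Theta_\varrho=\cosh r .
\]
Define $\vartheta(\varrho)$ by
$V(\vartheta(\varrho))=h_{E_{\varrho-\varrho'}}(r(\varrho),x)$. By the coarea
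formula for $d(\cdot,E)$, the right side is absolutely continuous. Wherever it
is less than $1$, its derivative is $\Pi+r_\varrho\partial_rF$ almost
everywhere, evaluated at the set $E_{\varrho-\varrho'}$. So, almost everywhere
on $\{\vartheta<\Theta\}$, Theorem~\ref{thm:iso} and Lemma~\ref{lem:grad} give
\[
 \frac d{d\varrho}(\Theta-\vartheta)
 \le-\sinh r\,(\cot\vartheta-\cot\Theta)\,\partial_r\vartheta
 \le\frac{\sinh r}{\sin\Theta}\,(\Theta-\vartheta).
\]
Here $\partial_r\vartheta$ is taken with the set fixed. Since
$\vartheta\ge\Theta$ initially, Gr\"onwall's lemma gives $\vartheta\ge\Theta$
throughout.

\emph{General case.}
The strip $\Omega_c$ is open and convex. So $(s',\sigma')$ can be joined to
$(s,\sigma)$ inside it by a finite staircase along which both coordinates are
nondecreasing. On the steps that change $s$, move the base point along a
minimizing geodesic from $x'$ to $x$ and apply Case~1. On the other steps apply
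Case~2, and use $(E_\eps)_{\eps'}\subset E_{\eps+\eps'}$.
\end{proof}

For a smooth positive function $f$ and $(s,\sigma)\in\Omega_c$, define the
quantile
\[
 f^*(x;s,\sigma,c)=\max\bigl\{\lambda:(x,\{f\ge\lambda\})\text{ dominates }(s,\sigma)\bigr\}.
\]
It lies in $[\min f,\max f]$. Set $f^*=0$ when $(s,\sigma)\notin\Omega_c$. Put
\[
 d\mathfrak m(c)=\frac{c\,dc}{(c^2-1)^{(n+1)/2}},\qquad
 N_q=\frac{2^{-\beta}\Gamma(q)\Gamma(\gamma)}{\kappa_n\Gamma(n/2)} .
\]

\begin{lemma}\label{lem:rep}
If $0<\gamma<\frac n2$, then for every $x\in M$ and every $s\in\R$,
\[
 N_q\sech^\beta(s)\,P_{2\gamma}^{-1}f(x)
 =\int_1^\infty\!\!\int_\R\bigl(c-\cosh(s-\sigma)\bigr)_+^{q-1}
  \sech^q(\sigma)\,f^*(x;s,\sigma,c)\,d\sigma\,d\mathfrak m(c).
\]
\end{lemma}

\begin{proof}
The quantile depends on $(s,\sigma,c)$ only through $(r,b)$. The mean of a
function is the integral of its quantiles, so
$h_f(r,x)=\int_\R f^*\,\Phi'(b)\,db$. For fixed $r$, \eqref{eq:rb} gives
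\[
 (\tau^2-1)^{-n/2}\,\Phi'(b)\,db=\kappa_n(\tau^2+\eta^2-1)^{-(n+1)/2}\,d\eta .
\]
Lemma~\ref{lem:mellin} therefore becomes
\[
 N_qP_{2\gamma}^{-1}f(x)=\iint_{\tau>1}(\tau-1)^{q-1}
 (\tau^2+\eta^2-1)^{-(n+1)/2}f^*\,d\tau\,d\eta .
\]

For fixed $s$, the map $(c,\sigma)\mapsto(\tau,\eta)$ is a bijection from
$\{c>\cosh(s-\sigma)\}$ onto $\{\tau>1\}$. Indeed, the modulus in
\eqref{eq:zeta} determines $c>1$, the argument then determines $\varrho$ modulo
$2\pi$, and $\tau>1$ forces $\sin\varrho>0$. Polar coordinates give
$d\tau\,d\eta=c\sin^2\varphi\,\sin\varrho\,dc\,d\sigma$. Now substitute
\eqref{eq:zeta2}. The total power of $\sin\varphi=\sech s$ is $q-n=-\beta$, and
that of $\sin\varrho=\sech\sigma$ is $q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:proofB}

Since $w$ is Lipschitz, there is a least $R\ge0$ for which \eqref{eq:modulus}
holds, namely
\[
 \sinh R=\sup_{x\ne x'}\frac{\sinh(|w(x)-w(x')|/2)}{\sin(d(x,x')/2)} .
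\]
We suppose that $R>0$ and derive a contradiction. By \eqref{eq:hyp},
\begin{equation}\label{eq:fmod}
 f(z)\ge e^{-q\omega_R(d(z,z'))}f(z')\qquad\text{for all }z,z'\in M .
\end{equation}

The function $\delta(a)=\theta(-R+a)-\theta(-R-a)$ increases from $0$ to $\pi$
on $[0,\infty)$, and $\delta(a)\le2a$. It satisfies
$\sin(\delta(a)/2)=\sinh a/\sqrt{\cosh(R+a)\cosh(R-a)}$, and hence
\begin{equation}\label{eq:omega}
 \omega_R(\delta(a))=\log\frac{\cosh(R+a)}{\cosh(R-a)} .
\end{equation}
Since $\diam M<\pi$, there is $a_0<\infty$ with $\delta(a_0)=\diam M$.

Let $x\ne x'$ be arbitrary, and choose $a\in(0,a_0]$ with $\delta(a)=d(x,x')$.
Put
\[
 s=-R+a,\quad s'=-R-a,\qquad
 \xi=w(x)-\log\cosh s,\quad\xi'=w(x')-\log\cosh s' .
\]
For $v>0$ and $c>1$, put $\sigma_\pm=-R\pm v$ and
\begin{align*}
 X_\pm&=\sech^q(\sigma_\pm)\,f^*(x;s,\sigma_\pm,c),&
 A&=(c-\cosh(a-v))_+,\\
 X'_\pm&=\sech^q(\sigma_\pm)\,f^*(x';s',\sigma_\pm,c),&
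 B&=(c-\cosh(a+v))_+ .
\end{align*}
Note that $A\ge B$.

\smallskip
\emph{Step 1: reflection inequalities.}
Apply Proposition~\ref{prop:compare} to superlevel sets of $f$, with
$\sigma=\sigma'=\sigma_\pm$. This gives
\begin{equation}\label{eq:same}
 X_+\ge X'_+\quad\text{and}\quad X_-\ge X'_-\qquad\text{where }B>0 .
\end{equation}
Next suppose that $A>0$. Let $\lambda=f^*(x';s',\sigma_-,c)$ and
$E=\{f\ge\lambda\}$. By Proposition~\ref{prop:compare}, $(x,E_{\delta(v)})$
dominates $(s,\sigma_+)$. By \eqref{eq:fmod} and \eqref{eq:omega}, we have
$f\ge\lambda(\cosh\sigma_+/\cosh\sigma_-)^q$ on $E_{\delta(v)}$. Hence
\begin{equation}\label{eq:refl}
 X_+\ge X'_-\qquad\text{where }A>0 .
\end{equation}

\smallskip
\emph{Step 2: an identity.}
We claim that
\begin{equation}\label{eq:identity}
 N_q\int_{\xi'}^{\xi}e^{\beta u}\,du=\mathcal R+\mathcal S,
\end{equation}
where
\begin{align*}
 \mathcal R&=\int_1^\infty\!\!\int_0^\infty(A^{q-1}-B^{q-1})(X_+-X'_-)\,dv\,d\mathfrak m(c),\\
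 \mathcal S&=\int_1^\infty\!\!\int_0^\infty B^{q-1}\bigl[(X_+-X'_+)+(X_--X'_-)\bigr]\,dv\,d\mathfrak m(c).
\end{align*}
Set
\[
 \mathcal U=\sech^\beta(s)\,P_{2\gamma}^{-1}f(x)-\sech^\beta(s')\,P_{2\gamma}^{-1}f(x').
\]
If $\beta\ne0$, then $P_{2\gamma}^{-1}f=\beta^{-1}e^{\beta w}$, and so
$\mathcal U=\int_{\xi'}^\xi e^{\beta u}du$.

Suppose first that $\gamma<\frac n2$. Apply Lemma~\ref{lem:rep} at $(x,s)$ and
at $(x',s')$, and split the $\sigma$-integrals at $-R$. We get
\[
 N_q\,\mathcal U=\iint\bigl[A^{q-1}(X_+-X_-')+B^{q-1}(X_--X_+')\bigr]dv\,d\mathfrak m
 =\mathcal R+\mathcal S .
\]
This proves \eqref{eq:identity} in that case.

For $\frac n2\le\gamma<\frac n2+1$ we use analytic continuation. Keep
$f,x,x',R,a$ fixed, and regard $q$ as a complex variable in the strip
$\frac n2<\operatorname{Re}q<n+1$, with $\beta=n-q$ and $\gamma=q-\frac n2$. The
quantiles do not depend on $q$. The computation above shows that
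$N_q\mathcal U=\mathcal R+\mathcal S$ for real $q<n$. We examine the three
terms.
\begin{itemize}
\item By \eqref{eq:P}, $N_q\mathcal U$ is holomorphic in the strip. The only
possible pole is at $q=n$ and comes from $\ell=0$. It cancels in the
difference.

\item $\mathcal R$ is holomorphic in the strip, because its integral converges
locally uniformly. For $c\le2$, the $v$-integral is
$O((c-1)^{\operatorname{Re}q-1/2})$. For $c\ge2$,
\[
 |A^{q-1}-B^{q-1}|=O(c^{\operatorname{Re}q-2}e^v),\qquad
 |X_+|+|X_-'|=O(e^{-v\operatorname{Re}q}).
\]
The first bound follows from the mean value theorem if $\cosh(a+v)\le c/2$, and
from $c=O(e^v)$ otherwise. So the $v$-integral is
$O(c^{\operatorname{Re}q-2})$. In both ranges the bound is
$\mathfrak m$-integrable.

\item By \eqref{eq:same}, $\mathcal S$ is a sum of integrals of
$(B\sech\sigma_\pm)^q$ against positive measures that do not depend on $q$. So
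$\mathcal S$ is the Laplace transform of a positive measure.
\end{itemize}
By Landau's theorem \cite[Chapter~II, \S5]{Widder}, a finite endpoint of the
real interval of convergence of such a transform is a singular point. Since
$N_q\mathcal U-\mathcal R$ is holomorphic in the strip, $\mathcal S$ converges
there. Hence $N_q\mathcal U=\mathcal R+\mathcal S$ for all
$q\in(\frac n2,n+1)$.

This proves \eqref{eq:identity} when $\beta<0$. When $\beta=0$, we have
$f=P_nw+\Gamma(n)$. The value of the continued function $\mathcal U$ at $q=n$ is
then
\[
 \log\sech s-\log\sech s'+w(x)-w(x')=\xi-\xi',
\]
so \eqref{eq:identity} holds in this case too.

\smallskip
\emph{Step 3: a strict gain.}
By Step~1, the integrands of $\mathcal R$ and $\mathcal S$ are nonnegative.
Restrict $\mathcal R$ to the rectangle
\[
 a_0+1\le v\le a_0+2,\qquad c_0\le c\le c_0+1,\qquad
 \text{where }c_0=1+\cosh(2a_0+2).
\]
In what follows, $\eps_1,\eps_2,\eps_3$ are positive constants independent of
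$x$ and $x'$. On the rectangle, $1\le B\le A\le c_0+1$ and
$A-B=2\sinh a\sinh v$. Since $q>1$, we get $A^{q-1}-B^{q-1}\ge\eps_1a$. By
\eqref{eq:fmod}, $\max f\le e^{q\omega_R(\delta(a_0))}\min f$. So, by
\eqref{eq:omega},
\[
 X_+-X_-'\ge\sech^q(\sigma_+)
 \Bigl(1-e^{q\omega_R(\delta(a_0))-q\omega_R(\delta(v))}\Bigr)\min f\ge\eps_2 .
\]
The numbers $\xi,\xi'$ are bounded independently of $x,x'$, and
$a\ge d(x,x')/2$. Thus \eqref{eq:identity} gives $\xi-\xi'\ge\eps_3d(x,x')$. By
\eqref{eq:omega}, this says
\[
 w(x')-w(x)\le\omega_R(d(x,x'))-\eps_3\,d(x,x')\qquad\text{for all }x,x'\in M .
\]
Since $0\le\partial_R\omega_R(d)\le d\cosh R$, the bound \eqref{eq:modulus}
holds with a smaller value of $R$. This is a contradiction. Hence $R=0$ and $w$
is constant. \qed

\section{Proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:C}}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Scale so that $\Ric=(n-1)g$. Write $\hat g=e^{2w}g$ and
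$Q_{2k}(\hat g)=\Lambda$, so that $\mathcal N_k(w)=\Lambda e^{qw}$. Integration
gives
\begin{equation}\label{eq:Lambda}
 \Lambda\int_Me^{qw}d\mu=\frac{\Gamma(q)}{\Gamma(\beta+1)}\int_Me^{\beta w}d\mu .
\end{equation}

Suppose that $2k\le n+1$. Then $\beta>-1$, so $\Lambda>0$, and
$f=\Lambda e^{qw}$ satisfies \eqref{eq:hyp}. If $M$ is not the unit sphere,
Theorem~\ref{thm:B} shows that $w$ is constant.

On the unit sphere the conclusion is known. For $2k=n$ it is the theorem of
Chang and Yang \cite{ChangYang}. For $2k\ne n$, the kernel of $P_{2k}^{-1}$ is a
constant multiple of $|x-z|^{2k-n}$. Stereographic projection and scaling turn
the equation into
\[
 u(x)=\int_{\R^n}|x-z|^{2k-n}\,u(z)^{\frac{n+2k}{n-2k}}\,dz .
\]
By \cite{CLO} and \cite[Theorems~1.1 and~1.5]{Li}, its smooth positive
solutions are multiples of $(\lambda^2+|x-x_0|^2)^{k-n/2}$. These correspond to
the metrics in the statement.

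Finally let $2k=n+2$, so that $\beta=-1$. Then \eqref{eq:Lambda} gives
$\Lambda=0$, and $e^{-w}$ lies in the kernel of $P_{2k}$. By \eqref{eq:P}, only
$\ell=0$ and $\ell=1$ contribute to this kernel. By the Lichnerowicz--Obata
theorem, either $w$ is constant, or $M$ is the unit sphere and $e^{-w}$ is the
restriction of an affine function. In the latter case $\hat g$ is a multiple of
a conformal pullback of $g$.
\end{proof}

\begin{remark}\label{rem:sharp}
Theorem~\ref{thm:A} fails when $n$ is even and $2k\ge n+4$. On the unit sphere,
$P_{2k}$ then annihilates all polynomials of degree at most $2$. So
$u^{4/(n-2k)}g$ has $Q_{2k}=0$ for every such polynomial $u$ that is positive on
the sphere. This family has dimension greater than $n+2$, which is the dimension
of the family of Einstein metrics in the conformal class.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
On the unit sphere this is Beckner's inequality \cite{Beckner}. Otherwise fix
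$1<p<\frac{n+2k}{n-2k}$. By the Rellich theorem, the quotient
$\int uP_{2k}u\,d\mu/\|u\|_{p+1}^2$ has a minimizer $u$. Normalize it so that
$P_{2k}u=|u|^{p-1}u$. The minimum is then $\|u\|_{p+1}^{p-1}$.

Each factor of $P_{2k}$ has a positivity-preserving inverse, so
$\tilde u=P_{2k}^{-1}|u|^p\ge|u|$. By H\"older's inequality, the quotient of
$\tilde u$ is at most $\|u\|_{p+1}^p/\|\tilde u\|_{p+1}$. Minimality therefore
forces $\tilde u=|u|$. By subcritical elliptic regularity and the maximum
principle, $\tilde u$ is a smooth positive solution of
$P_{2k}\tilde u=\tilde u^p$. It is constant by Theorem~\ref{thm:B}. So the
minimum equals $P_{2k}1=\Gamma(\frac n2+k)/\Gamma(\frac n2-k)$. Now let
$p\uparrow\frac{n+2k}{n-2k}$.
\end{proof}

\end{document}
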